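# Symplectic invariant theory gives exactly the Faber–Zagier relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morita described how symplectic invariant tensors degenerate as the genus decreases, and deduced a family of relations among the Mumford–Morita–Miller classes. We determine the span of this family in every genus and degree. On $M_g$ it is the Faber–Zagier ideal, and on $M_{g,1}$ it is Pixton's ideal. More generally, the Faber–Zagier relations on all powers of the universal curve are equivalent to a single Pfaffian identity. The quotient rings are rings of symplectic invariant tensors with coefficients in Morita's algebra $\wedge^*U/([2^2])$.

## 1. Introduction

Fix $g\ge2$. Put $\chi=2-2g$, $H=H_1(\Sigma_g;\mathbb Q)$, $U=\wedge^3H/H$ and $\mathbb N=\{0,1,\dots\}$.

### 1.1 Previous results

Morita [M, Theorems 1.1 and 1.4], extending Hanlon–Wales [HW], decomposes the space of chord diagrams on $2k$ points into eigenspaces $E_\lambda$, $|\lambda|=k$. He shows that the kernel of its surjection onto $(H^{\otimes 2k})^{\mathrm{Sp}}$ is
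$$\mathcal K_{2k}=\bigoplus_{|\lambda|=k,\ \lambda_1>g}E_\lambda .$$
From each $\zeta\in\mathcal K_{6d}$ he obtains relations $\alpha_{\bar\Gamma_\zeta}=0$ on $M_g$ and $\alpha_{\Gamma^{(p)}_\zeta}=0$ on $M_{g,1}$ [M, Theorem 6.3]. He conjectures that these are all the relations in cohomology [M, Conjecture 6.5]. He evaluated them only for $\lambda=[3d]$ [M03].

The largest known system of relations on $M_g$ is that of Faber–Zagier (FZ). It was proved by Pandharipande–Pixton [PP] using stable quotients, and extended to pointed and stable curves in [Pi1, PPZ]. It is complete on $M_g$ for $g\le23$ (Faber) and for $g=25$ (Pixton). The other cases are open [Pi2].

Relations close to Morita's come from the universal Jacobian [RW1, Y]. By computer, Yin recovered all FZ relations from the Jacobian for $g\le 24$ [Y]. Drummond-Cole and Tavakol [DT] raised the problem of obtaining more FZ relations on powers of the universal curve in this way. In the opposite direction, Clader–Janda [CJ] showed that the double ramification relations follow from Pixton's. To my knowledge, the FZ relations had not been derived in general from invariant theory or from the Jacobian.

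### 1.2 New results

Let $K=\mathbb Q[\kappa_1,\kappa_2,\dots]$, with $\deg\kappa_r=r$, $\kappa_0=2g-2$ and $\kappa_{-1}=0$. Put
$$A(t)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}t^i,\qquad B(t)=\sum_{i\ge0}\frac{(6i)!}{(3i)!(2i)!}\frac{6i+1}{6i-1}t^i,$$
$$\Psi=\Psi_0A+\Psi_1B,\qquad \Psi_0=1+tp_3+t^2p_6+\cdots,\qquad \Psi_1=p_1+tp_4+t^2p_7+\cdots .$$
Define $\{t^r\}_\kappa=\kappa_r$, extended linearly, and let $\Omega=\exp(-\{\log\Psi\}_\kappa)$. Write $[\ ]_d$ for the part of degree $d$, and $[\ ]_{d,\sigma}$ for its coefficient of $p^\sigma$. Call a pair $(w,d)$ **admissible** if
$$3d-w-g-1\in2\mathbb N .$$

The *Faber–Zagier ideal* of $K$ is generated by the $[\Omega]_{d,\sigma}$ with $(|\sigma|,d)$ admissible. *Pixton's ideal* of $K[\psi]$ is generated by

- $[\Omega\,A(\psi)/\Psi(\psi)]_{d,\sigma}$ with $(|\sigma|,d)$ admissible, and
- $[\Omega\,B(\psi)/\Psi(\psi)]_{d,\sigma}$ with $(|\sigma|+1,d)$ admissible.

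These are the relations of [Pi1] restricted to $M_{g,1}$. The denominator appears because the kappa classes used there are our $\kappa_r+\psi^r$.

**Theorem 1.** *Let $g\ge2$ and $d\ge1$, and let $\zeta$ range over $\mathcal K_{6d}$.*

1. *The polynomials $\alpha_{\bar\Gamma_\zeta}$ span exactly the degree $d$ part of the Faber–Zagier ideal.*
2. *The polynomials $\alpha_{\Gamma^{(p)}_\zeta}$ span exactly the degree $d$ part of Pixton's ideal. Those with $p=0$ suffice.*

We deduce this from a statement about all fibre powers $C_g^n$ of the universal curve. Section 2 defines their formal tautological rings $S_n$, the ideals $\mathsf{FZ}_n$ of FZ relations, and the ideals $\mathsf P_n$ of consequences of the identity $\wedge^{2g+2}H=0$.

**Theorem 2.** *$\mathsf P_n=\mathsf{FZ}_n$ for all $g\ge2$ and $n\ge0$.*

Let $\mathsf A_g$ be the quotient of $\wedge^*U$ by the ideal generated by the $[2^2]$-isotypic part of $\wedge^2U$.

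**Theorem 3.** *The module $\mathsf B_g=\mathsf A_g\otimes H^*(\Sigma_g;\mathbb Q)$ has an $\mathrm{Sp}$-equivariant structure of graded-commutative Frobenius algebra over $\mathsf A_g$ such that*
$$S_n/\mathsf{FZ}_n\cong(\mathsf B_g^{\otimes n})^{\mathrm{Sp}}\qquad(n\ge0),$$
*with tensor products over $\mathsf A_g$. In particular, $\mathsf A_g^{\mathrm{Sp}}$ is $K$ modulo the Faber–Zagier ideal.*

Morita's space $(H^{\otimes n})^{\mathrm{Sp}}$ is the summand with constant coefficients and all factors in $H$. Theorem 3 therefore extends his description of the degeneration to coefficients in all of $\mathsf A_g$.

Section 8 gives consequences. These include a proof of the FZ relations without virtual classes, and Morita's conjecture for $M_{25}$. For general $g$ we show that his conjecture is equivalent to the cohomological FZ conjecture; we do not settle it.

## 2. Formal tautological rings

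For a finite set $I$, let $S_I$ be the commutative $K$-algebra with degree one generators $\Delta_{ij}=\Delta_{ji}$ for $i,j\in I$, and relations
$$\Delta_{ij}\Delta_{ik}=\Delta_{ij}\Delta_{jk}.$$
Indices may coincide, and we write $\epsilon_i=\Delta_{ii}=-\psi_i$. We abbreviate $S_{[n]}$ to $S_n$, where $[n]=\{1,\dots,n\}$.

A monomial is a graph on $I$. The relations slide one edge along another, so they remember exactly the components and their first Betti numbers. Hence $S_I$ has the $K$-basis $\prod_L\Delta_L\epsilon_L^{r_L}$. Here $L$ runs over the blocks of a partition of $I$, and $\Delta_L$ is any tree on $L$.

Maps of sets induce substitution homomorphisms. Integration $\int_i:S_I\to S_{I\setminus i}$ deletes $i$ from its block if that block has other elements. On a singleton it replaces $\epsilon_i^r$ by $(-1)^r\kappa_{r-1}$. These are the usual rules on $C_g^I$. Integrations commute with each other and satisfy the projection formula.

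A *tautological ideal* is a family of ideals of the rings $S_I$ that is stable under substitution and integration. Substitution is integration against diagonals. So the tautological ideal generated by $h\in S_N$ is spanned by the elements $\int_{[N]}fh$ with $f\in S_{I\sqcup[N]}$.

**The ideal $\mathsf{FZ}$.** We use the form of the FZ relations on $C_g^n$ from [PTY], up to normalization. Put
$$C_1=B/A,\qquad C_{n+1}=288\,t\,(3t\partial_t-n)C_n,\qquad \{t^r\}_L=(-1)^{|L|-1}\Delta_L\psi_L^{r-|L|+1}.$$
Note that $t^{n-1}$ divides $C_n$. Let $\mathsf{FZ}$ be the tautological ideal generated by
$$FZ_{n,d}=\Big[\exp(-\{\log A\}_\kappa)\sum_{\mathcal Q}\prod_{L\in\mathcal Q}\{C_{|L|}\}_L\Big]_d,\qquad (n,d)\text{ admissible},$$
where $\mathcal Q$ runs over the set partitions of $[n]$. Section 5 proves that $\mathsf{FZ}_0$ and $\mathsf{FZ}_1$ are the two ideals of §1.2.

**The ideal $\mathsf P$.** We use the standard Künneth projectors, as in [PTY]:
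$$c=\frac{\kappa_1}{2\chi},\qquad \omega_i=\frac{\epsilon_i-c}{\chi},\qquad \pi_{ij}=\Delta_{ij}-\omega_i-\omega_j .$$
For $j\ne i,k$, direct calculation gives
$$\int_j1=0,\quad\int_j\omega_j=1,\quad\int_j\omega_j^2=0,\quad\int_j\pi_{ij}=\int_j\pi_{ij}\omega_j=0,\quad\int_j\pi_{ij}\pi_{jk}=\pi_{ik}.\tag{1}$$
Also $\pi_{ii}=(\chi-2)\omega_i+c$, so $\int_i\pi_{ii}=-2g$.

Let $P_m\in S_{2m}$ be the sum of $\prod\pi_{ij}$ over all perfect matchings of $[2m]$. Let $\mathsf P$ be the tautological ideal generated by $P_{g+1}$. Expanding along the first point shows that $P_m\in\mathsf P$ for all $m>g$.

## 3. The FZ relations as Gaussian integrals

The series $A$ and $B$ are known to be expansions of Airy integrals (see [BJP]). We use the same integral, with the integration variable replaced by a formal cohomology class on the curve.

Let $\mathcal F_I=\bigoplus_{N\ge 0}(S_{I\sqcup[N]})_{\mathfrak S_N}$, and write the class of $f$ as $\int_{[N]}f\,y_1\cdots y_N$. Multiply such expressions using disjoint sets of dummy indices. Substitution and integration in $I$ act on $f$. With $y_i=\int_z\Delta_{iz}y_z$, the notation agrees with these operations.

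Give $y$ degree $1/2$ and each integral degree $-1$. We allow infinite sums whose degrees tend to $+\infty$. Define
$$E\Big[\int_{[N]}f\,y_1\cdots y_N\Big]=\int_{[N]}f\sum_{\text{matchings of }[N]}\ \prod\Delta_{ij}.$$
The map $E$ is $S_I$-linear, preserves degree, and commutes with substitution and integration. It satisfies Wick's rule: on a product of elements linear in $y$, it is the sum over matchings of the products of pairwise expectations.

Set
$$x_i=1+y_i,\qquad T=\tfrac16\int_zy_z^3,\qquad\langle G\rangle=E[Ge^{-T}].$$
Since $T$ has degree $1/2$, this sum is finite in each degree.

Say that $G$ has **weight** $w$ if it is a linear combination of elements $\int_{[N]}f\,x_1\cdots x_N$ with $3\deg f-2N=w$. Thus $x$ has weight $1$, a class in $S_I$ of degree $r$ has weight $3r$, and an integral has weight $-3$. Weights add in products.

We compare with the scalar case, where $y$ is a Gaussian variable of variance $\hbar$:
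$$Z(v,\hbar)=E\big[e^{v(1+y)-y^3/6\hbar}\big]\in\mathbb Q[[v,\hbar]].$$
Primes denote $\partial_v$. Put $\hbar=288t$ and $\phi=1+2\hbar v$. The moments $E[y^{2r}]=(2r-1)!!\,\hbar^r$ and integration by parts give
$$Z(0,\hbar)=A(t),\qquad Z'(0,\hbar)=-B(t),\qquad Z''=\phi Z.\tag{2}$$

Let $v(\hbar)=\sum_{r\ge0}v_r\hbar^r$ with formal variables $v_r$, and let $\{\hbar^r\}=\int_z\epsilon_z^{r+1}$. Then
$$\Big\langle x_1\cdots x_n\,e^{\int_z x_z\epsilon_zv(\epsilon_z)}\Big\rangle=\exp\{\log Z\}\sum_{\mathcal Q}\prod_{L\in\mathcal Q}\Delta_L\cdot\Big(\hbar^{1-|L|}\partial_v^{|L|}\log Z\Big)\Big|_{\hbar=\epsilon_L},\tag{3}$$
where $v=v(\hbar)$ is substituted after differentiating.

To prove (3), expand both sides in Wick diagrams, writing the scalar source as $(\hbar v)y/\hbar$. The combinatorial coefficients are the same on both sides. Apart from source factors, a connected diagram with $e$ edges and $u$ integrated vertices has scalar value $\hbar^{e-u}$. Its formal value is $\int\epsilon^{e-u+1}$ if it contains no marked point. It is $\Delta_L\epsilon_L^{e-u-|L|+1}$ if its set of marked points is $L\neq\emptyset$. The connected scalar diagrams sum to $\log Z$ and its derivatives, which gives (3).

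**Lemma 4.** *$\mathsf{FZ}_I$ is spanned by the classes $[\langle G\rangle]_d$, where $G\in\mathcal F_I$ has weight $w$ and $(w,d)$ is admissible.*

*Proof.* The series $Z$ is the formal expansion of
$$(2\pi\hbar)^{-1/2}\int e^{-(x^3-3\phi x+2)/6\hbar}\,dx$$
at its critical point $x=\phi^{1/2}$. Rescaling $x$ by $\phi^{1/2}$ gives $Z'/Z=\phi^{1/2}f_1(\hbar\phi^{-3/2})$, and $f_1=-B/A$ by (2).

Since $\partial_v=2\hbar\partial_\phi$, induction gives
$$\partial_v^n\log Z=\phi^{n/2}f_n(\hbar\phi^{-3/2}),\qquad f_{n+1}=\hbar(n-3\hbar\partial_\hbar)f_n .$$
Hence $f_n=(-1)^nC_n(t)$. At $v=0$, formula (3) becomes
$$[\langle x_1\cdots x_n\rangle]_d=(-1)^n(-288)^{-d}FZ_{n,d}.$$
Finally, for $G=\int_{[N]}f\,x_1\cdots x_N$ we have $[\langle G\rangle]_d=\int_{[N]}f\,[\langle x_1\cdots x_N\rangle]_{d'}$ with $d'=d+N-\deg f$. Since $3d'-N=3d-w$, the two admissibility conditions agree. ∎

## 4. Proof of Theorem 2

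The idea is to remove part of the cubic term $T$. This does not change the span of the relations, and the remaining integral can be computed exactly.

Put
$$a=\int_z\omega_zy_z,\qquad b=\int_zy_z,\qquad \xi_i=\int_z\pi_{iz}y_z,\qquad s=1+a,\qquad q=\int_z\xi_z^2 .$$
Then $x_i=s+b\omega_i+\xi_i$. By (1) we also have $s=\int\omega x$, $b=\int x$ and $\xi_i=\int_z\pi_{iz}x_z$. So $s$, $b$, $\xi_i$ have weights $1$, $-2$, $1$. Again by (1),
$$E[ab]=1,\qquad E[\xi_i\xi_j]=\pi_{ij},\qquad E[a^2]=E[b^2]=E[a\xi_i]=E[b\xi_i]=0.\tag{4}$$

**Step 1: removing part of $T$.** Expanding $y=a+(b\omega+\xi)$ and using (1) gives
$$T=T_0+R,\qquad T_0=\tfrac12a^2b+\tfrac12aq,\qquad R=\tfrac16\int_z(y_z-a)^3=\tfrac16\int_z(x_z-s)^3 .$$
The first expression for $R$ shows that it has degree $1/2$. The second shows that it has weight $0$.

Put $\langle G\rangle_0=E[Ge^{-T_0}]$. Then
$$\langle G\rangle=\sum_r\frac{(-1)^r}{r!}\langle GR^r\rangle_0,\qquad\langle G\rangle_0=\sum_r\frac1{r!}\langle GR^r\rangle .\tag{5}$$
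Both sums are finite in each degree, and $GR^r$ has the same weight as $G$. So Lemma 4 remains true with $\langle\ \rangle_0$ in place of $\langle\ \rangle$.

**Step 2: exact evaluation.** Every $G$ of weight $w$ is a linear combination of elements
$$s^kb^jF,\qquad F=\int_{[N]}f\,\xi_1\cdots\xi_N,\qquad k,j\ge0,\qquad w=k-2j+3\deg f-2N .$$
If $N$ is odd, then $\langle s^kb^jF\rangle_0=0$. Suppose $N=2m$, so that $E[F]=\int_{[2m]}fP_m$. We claim that
$$\langle s^kb^jF\rangle_0=(\ell-1)(\ell-3)\cdots(\ell-2j+1)\int_{[2m]}fP_m,\qquad\ell=k+g-m.\tag{6}$$
The product has $j$ factors.

In $E[qF]$, the two factors of $q$ either pair with each other, giving $-2g$, or are inserted into one of the $m$ pairs of $F$ in one of two ways. Thus $E[qF]=(2m-2g)E[F]$. Iterating,
$$\sum_r\frac{(-a/2)^r}{r!}E[q^rF]=\sum_r\binom{g-m}{r}a^rE[F]=s^{g-m}E[F].$$
By (4) and Wick's rule, the expectation over $(a,b)$ factors from that over $\xi$. So the left side of (6) is $\nu(\ell,j)E[F]$, where
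$$\nu(\ell,j)=E\big[s^\ell b^je^{-a^2b/2}\big]\qquad(\ell\in\mathbb Z).$$
We have $E[a^ib^j]=i!\,\delta_{ij}$. Hence $\nu(\ell,0)=1$, and $E[bh]=E[\partial_ah]$ for $h=h(a,b)$. Taking $h=s^\ell b^je^{-a^2b/2}$ gives
$$\nu(\ell+1,j+1)=\ell\,\nu(\ell-1,j).$$
This proves (6).

**Step 3: comparison.** The class (6) has degree $d=\deg f-m$. Therefore
$$3d-w-g-1=2j-1-\ell.\tag{7}$$
So $(w,d)$ is admissible exactly when $\ell$ is odd and $\ell\le2j-1$.

Suppose this holds. If $m\le g$, then $\ell\ge0$, so $\ell\in\{1,3,\dots,2j-1\}$ and (6) vanishes. If $m>g$, then (6) lies in $\mathsf P$. Hence $\mathsf{FZ}\subset\mathsf P$.

Conversely, take $k=j=0$ and $m=g+1$. Then $\ell=-1$, the pair $(w,d)$ is admissible, and (6) equals $\int fP_{g+1}$. These elements span $\mathsf P$, so $\mathsf P\subset\mathsf{FZ}$. ∎

## 5. The classical form of the relations

**Proposition 5.** *$\mathsf{FZ}_0$ is the Faber–Zagier ideal, and $\mathsf{FZ}_1$ is Pixton's ideal.*

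*Proof.* **Reducing the generators.** Let $\partial_i$ be the derivation with $\partial_iy_z=\Delta_{iz}$ that commutes with integration over the other points. It removes one factor $x$ and raises weight by $2$. Wick's rule gives $E[y_iG]=E[\partial_iG]$. Since $\partial_iT=y_i^2/2$, we obtain
$$\langle x_i^2G\rangle=\langle G\rangle+2\langle\partial_iG\rangle.\tag{8}$$
By (5), (6) and (7), for $G$ of weight $w$ we also have
$$[\langle bG\rangle]_d=(w+g-1-3d)\,[\langle G\rangle]_d.\tag{9}$$
If $(w-2,d)$ is admissible, then either $(w,d)$ is admissible or the scalar in (9) is zero.

In Lemma 4 we may take $G$ to be an element of $S_I$ times a monomial in the $x_i$ and the $\int x^n\epsilon^r$. Use (8), under an integral sign if necessary, to lower any exponent of $x$ that is at least $2$. Use (9) to remove factors $\int x$. Each step reduces the number of factors $x$ and produces only admissible terms. So it suffices to use products of distinct $x_i$ and of factors $\int x\epsilon^{r+1}$ with $r\ge0$. Such a factor has weight $3r+1$. The expectations of these products are given by (3).

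**Bookkeeping.** Let $|I|\le1$, and work modulo an arbitrary homogeneous ideal $\mathfrak a\subset S_I$. Give $v_r$ weight $3r+1$ and $p_j$ weight $j$, and give $\hbar$ and $t$ degree $1$. A term of degree $d$ whose monomial in these variables has weight $w$ has *excess* $w-3d$.

Say that a series has *type $n$* if all its excesses lie in $n+2\mathbb N$. Say that it is *$n$-regular* if none lies in $n-g-1-2\mathbb N$. Two facts follow from the definitions.

- (a) A series of type $k$ times an $n$-regular series is $(n+k)$-regular.
- (b) Regularity is preserved when each variable of weight $w$ is replaced by a series of type $w$ without constant term.

Put $X=\exp\{\log Z\}$. By the reduction above, $\mathsf{FZ}_0\subset\mathfrak a$ if and only if $X$ is $0$-regular. Likewise $\mathsf{FZ}_1\subset\mathfrak a$ if and only if $X$ is $0$-regular and $XZ'/Z$ is $(-1)$-regular. Outside braces we set $\hbar=\epsilon_1$.

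**Changing variables.** Let $Z_0,Z_1$ be the solutions of $Z''=(1+2\hbar v)Z$ with initial data $(1,0)$ and $(0,1)$ at $v=0$. By (2),
$$Z=Z_0A-Z_1B.$$
In the recursion for their Taylor coefficients, each step multiplies by $v^2$ or $\hbar v^3$. Hence $Z_0,Z_1,Z_0',Z_1'$ have types $0,1,-1,0$. Their Wronskian is $1$, so
$$A=Z_1'Z-Z_1Z',\qquad B=Z_0'Z-Z_0Z'.$$
By (a), the condition for $\mathsf{FZ}_1$ is therefore equivalent to: $XA/Z$ is $0$-regular and $XB/Z$ is $(-1)$-regular.

Write $Z=Z_0(A+uB)$ with $u=-Z_1/Z_0=\sum u_r\hbar^r$. The series $Z_0^{\pm1}$ and $\exp(\pm\{\log Z_0\})$ have type $0$. So by (a) we may replace $Z$ by $A+uB$ in all these conditions.

Moreover $u_r=-v_r+(\text{higher order terms in }v_0,\dots,v_r)$, and $u_r$ has type $3r+1$. Solving order by order shows that the inverse substitution has the same properties. By (b), we may treat the $u_r$ as independent variables of weight $3r+1$.

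The same argument applies to $\Psi=\Psi_0(A+uB)$ with $u=\Psi_1/\Psi_0$. Here $\Psi_0$ is a unit of type $0$, and the change from $(p_{3r},p_{3r+1})$ to $(p_{3r},u_r)$ is invertible and preserves weights. We arrive at the same conditions. So the ideals of §1.2 are contained in exactly the same ideals $\mathfrak a$ as $\mathsf{FZ}_0$ and $\mathsf{FZ}_1$. ∎

## 6. Proof of Theorem 1

### 6.1 Trivalent graphs

Let $\Pi$ be the projector on $S_I$ that applies the correspondence $\pi$ in every variable, and put $V_I=\Pi S_I$. Since $\Delta_{ij}=\pi_{ij}+\omega_i+\omega_j$, the identities (1) give
$$S_I=\bigoplus_{I=I_0\sqcup I_1\sqcup I_2}V_{I_1}\prod_{i\in I_2}\omega_i .\tag{10}$$
Every tautological ideal respects this decomposition.

To *contract* two indices $i,j$ means to apply $\int_i\int_j\pi_{ij}\,(\cdot)$. Put
$$\tau_{L,r}=\int_z\omega_z^r\prod_{i\in L}\pi_{iz},\qquad Y_{ijk}=\tau_{\{i,j,k\},0},\qquad\beta_{ij}=\tau_{\{i,j\},1}.$$
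Thus $Y$ is the Gross–Schoen class. By (1), contracting $i$ with $j$ acts as follows:
$$\tau_{L\sqcup i,r}\,\tau_{L'\sqcup j,r'}\mapsto\tau_{L\sqcup L',r+r'}-\tau_{L,r+1}\tau_{L',r'}-\tau_{L,r}\tau_{L',r'+1},\tag{11}$$
$$\tau_{L\sqcup\{i,j\},r}\mapsto(\chi-2)\tau_{L,r+1}+c\,\tau_{L,r}.\tag{12}$$
In particular, contracting two indices of $Y$ gives zero.

Consider trivalent graphs with legs labelled by $I$. They may be disconnected, and they may contain *free edges*, which join two legs. Such a graph has a value in $V_I$: put $Y$ at each vertex and $\pi$ on each free edge, and contract along the internal edges.

The next lemma is essentially known [KM, PTY, RW2]. We include a proof that covers every $g\ge2$.

**Lemma 6.** *$V_I$ is spanned over $\mathbb Q$ by values of trivalent graphs.*

*Proof.* Call the elements of this span *graphical*. They are closed under contraction and under products with disjoint indices. Since $\epsilon=\chi\omega+c$, the space $V_I$ is spanned by products of powers of $c$ and classes $\tau_{L,r}$, where $L$ may be empty. We induct on the height $|L|+2r$.

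In height at most $3$, the only nonzero classes are $1$, $\pi$ and $Y$. Let $Y\circ_kY$ denote two copies of $Y$ contracted along $k$ pairs of indices. Formulas (11) and (12) give
$$\begin{aligned}Y\circ_1Y&=\tau_{\{1,2,3,4\},0}-\beta_{12}\pi_{34}-\pi_{12}\beta_{34},\\ Y\circ_2Y&=(\chi-4)\beta+c\pi,\\ Y\circ_3Y&=2(\chi-3)c.\end{aligned}\tag{13}$$
As $\chi<0$ and $\tau_{\emptyset,2}=0$, the class $c$ and all classes of height $4$ are graphical.

Now let $h\ge3$, and assume the claim in heights at most $h+1$. Take $|L|+2r=h$ and contract $\tau_{L\sqcup i,r}$ with $Y_{jkl}$. By (11), the class
$$\tau_{L\sqcup\{k,l\},r}-\tau_{L,r+1}\pi_{kl}\tag{14}$$
is graphical. If $L\ne\emptyset$, contract $k$ with an element of $L$. After relabelling, the result is $(\chi-3)\tau_{L,r+1}+c\,\tau_{L,r}$. So $\tau_{L,r+1}$ is graphical.

Two kinds of classes of height $h+2$ remain. Those with second index $0$ are now graphical by (14). The class $\tau_{\emptyset,r+1}$ is graphical by (12) applied to $\tau_{\{i,j\},r}$. ∎

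### 6.2 Morita's classes

We use two known results.

The first is the second fundamental theorem for the symplectic group [DP]. In Morita's sign convention, it says that $\mathcal K_{2k}$ is spanned by *Pfaffian elements*. Such an element is formed by choosing $2g+2$ points, fixing a matching of the others, and summing over all matchings of the chosen points.

The second is the contraction formula of Kawazumi–Morita [KM]. Label the base point $0$. For a trivalent graph $\Gamma$ with $2d$ vertices, the formula reads
$$\alpha_\Gamma=\int_{\mathrm{Vert}(\Gamma)}\ \prod_{\text{edges }zw}(\Delta_{zw}-\Delta_{z0}-\Delta_{w0}+\epsilon_0),\tag{15}$$
up to a nonzero normalization depending only on $d$, which we ignore. This is an identity of polynomials in $\epsilon_0$ and the $\kappa_r$. Indeed, the coefficients on both sides are polynomial in $g$, and these classes are independent in the stable range.

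Put
$$Y^*_{ijk}=\int_z\prod_{l\in\{i,j,k\}}(\pi_{lz}-\pi_{l0})=Y_{ijk}-\pi_{0i}\pi_{jk}-\pi_{0j}\pi_{ik}-\pi_{0k}\pi_{ij}.$$
We have
$$\int_l(\pi_{lz}-\pi_{l0})(\pi_{lw}-\pi_{l0})=\Delta_{zw}-\Delta_{z0}-\Delta_{w0}+\epsilon_0.$$
So (15) is the value of $\Gamma$ with $Y^*$ at every vertex.

Contracting two indices of $Y^*$ gives $(\operatorname{tr}Y^*)_i=-\chi\pi_{0i}$. Hence
$$Y^*_{ijk}-Y_{ijk}=\chi^{-1}\sum_{\text{cyclic}}(\operatorname{tr}Y^*)_i\,\pi_{jk}.\tag{16}$$
The right side is Morita's graphical contraction at one vertex [M, Definition 6.2]. Thus $\alpha_{\Gamma^{(p)}}$ is the sum of the values obtained by replacing $Y^*$ with $Y^*-Y$ at $p$ vertices. The alternating sum $\alpha_{\bar\Gamma}$ is the value with $Y$ at every vertex.

### 6.3 End of the proof

By Theorem 2 and Proposition 5, it suffices to show that Morita's classes span $\mathsf P_0$ and $\mathsf P_1$. If $\zeta$ is a Pfaffian element, each of his classes is an integral of a multiple of $P_{g+1}$. So all his classes lie in $\mathsf P$.

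Conversely, $\mathsf P_0$ is spanned by the elements $\int_{[2g+2]}fP_{g+1}$. The projector $\Pi$ is self-adjoint and fixes $P_{g+1}$, so we may take $f\in V_{2g+2}$. By Lemma 6, we may take $f$ to be the value of a graph.

If this graph has a free edge, the integral vanishes, because contracting two indices of $P_{g+1}$ gives $(-2g+2g)P_g=0$. Otherwise its legs are $2g+2$ of the half-edges at its vertices. The integral is then $\alpha_{\bar\Gamma_\zeta}$ for a Pfaffian element $\zeta$. This proves part 1.

For $\mathsf P_1$, take $f\in S_{\{0\}\sqcup[2g+2]}$ and apply $\Pi$ in the variables $[2g+2]$. By Lemma 6, the result is a combination of products of graph values, factors $\pi_{0i}$, and powers of $\omega_0$. We have $\omega_0=(\pi_{00}-c)/(\chi-2)$, and $\pi_{00}$ is the contraction of $\pi_{0i}\pi_{0j}$. By (16) and the trace formula before it, both $Y$ and $\pi_{0i}$ are combinations of graphs with vertex $Y^*$.

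So we may take $f$ to be the value of a graph with $Y^*$ at every vertex. As before, the integral is zero or equals $\alpha_{\Gamma_\zeta}$ for a Pfaffian element $\zeta$. This proves part 2. ∎

## 7. Proof of Theorem 3

The link between the ideal $([2^2])$ and IH moves on graphs goes back to [GN, KM]; see also [RW2]. We give a direct argument for fixed $g$.

Regard $H$ as an odd vector space with a supersymmetric form $(\ ,\ )$, inverse form $\pi$, and superdimension $D=-2g$. All computations below are tensor identities, read with Koszul signs and supertraces.

**Step 1: the relations of $\mathsf A_g$.** Let $Y\in\wedge^1U\otimes H^{\otimes3}$ now denote the universal traceless cubic form. Define $c$ and $\beta$ by the last two equations of (13); then $\operatorname{tr}\beta=c$. Put
$$Q_{12|34}=Y\circ_1Y+\beta_{12}\pi_{34}+\pi_{12}\beta_{34},\qquad W=Q_{12|34}-Q_{13|24}.$$
Every contraction of two indices of $Q_{12|34}$ equals $(\chi-2)\beta+c\pi$. So $W$ is traceless. The group $\mathfrak S_4$ permutes the three tensors $Q$, so $W$ has symmetry type $[2,2]$. Its coefficients therefore lie in the $[2^2]$-isotypic part of $\wedge^2U$.

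They also span that part. By the first fundamental theorem, it is spanned by the coefficients of graphs with two vertices and four legs, projected to traceless tensors of type $[2,2]$. Graphs with a loop vanish, and the projection kills graphs with a free edge. The three remaining graphs have the same projections as the tensors $Q$, and the sum of the three $Q$ projects to zero. Hence
$$\mathsf A_g=\wedge^*U/(\text{coefficients of }W).$$

By both fundamental theorems and complete reducibility, $(\mathsf A_g\otimes H^{\otimes I})^{\mathrm{Sp}}$ is the space of trivalent graphs with legs $I$, modulo Pfaffian elements, graphs with a loop, and insertions of $W$. In $V_I$, the first have values in $\mathsf P$, and the others have value zero by (12) and (13). Lemma 6 thus gives a surjection
$$(\mathsf A_g\otimes H^{\otimes I})^{\mathrm{Sp}}\longrightarrow V_I/(V_I\cap\mathsf P_I).\tag{17}$$

**Step 2: the Frobenius algebra.** Let $\mathsf B_g=\mathsf A_g\otimes(\mathbb Q1\oplus H\oplus\mathbb Q\omega)$. Extend the form so that $1$ and $\omega$ are isotropic and orthogonal to $H$, with $(1,\omega)=1$.

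Define a commutative product with unit $1$ by requiring $(uv,w)$ to be symmetric in its three arguments, and by setting, for $u,v,w\in H$,
$$(uv,w)=Y(u,v,w),\quad(uv,\omega)=\beta(u,v),\quad(u\omega,\omega)=\gamma(u),\quad(\omega^2,\omega)=\delta.$$
We will choose $\gamma$ and $\delta$ so that all multiplication operators $M_u$ commute. This is equivalent to associativity. Start with $\gamma=0$ and $\delta=0$.

Each $M_u$ is self-adjoint, so each commutator of two such operators is skew. It also kills $1$. A skew operator that kills $1$ and has zero matrix coefficients on $H\times H$ has the form
$$N_p(z)=(1,z)p-(p,z)1,\qquad p\in\mathsf A_g\otimes H.$$
For $u,z\in H$, the $H$-component of $[M_u,N_p]z$ is
$$-(p,z)u-(u,z)p.\tag{18}$$

For $u,v,w,z\in H$, the pairing $(uv,wz)$ is the tensor $Q$, which is totally symmetric over $\mathsf A_g$. Hence $[M_v,M_w]=N_{\rho(v,w)}$ for some skew $\rho$. The Jacobi identity and (18) give
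$$\sum_{\text{cyclic in }u,v,w}\big((\rho(v,w),z)\,u+(u,z)\,\rho(v,w)\big)=0 .$$
Take the trace in $u$, and put $h(w)=\operatorname{tr}\rho(w,\cdot)$. This gives
$$(D-1)\rho(v,w)+h(w)v-h(v)w=0.$$
Introducing $\gamma$ adds $\gamma(w)v-\gamma(v)w$ to $\rho(v,w)$. So the choice $\gamma=h/(D-1)$ makes $\rho=0$.

Now $([M_v,M_\omega]u,z)=(\rho(z,u),v)=0$ for $u,v,z\in H$. So $[M_v,M_\omega]=N_{\sigma v}$ for some operator $\sigma$. The Jacobi identity for $M_v,M_w,M_\omega$ and (18) give
$$(\sigma w,z)v+(v,z)\sigma w=(\sigma v,z)w+(w,z)\sigma v .$$
Taking the trace in $w$ gives $D\sigma=(\operatorname{tr}\sigma)\,\mathrm{id}$. Introducing $\delta$ adds $\delta\cdot\mathrm{id}$ to $\sigma$ and leaves $M_v$ unchanged for $v\in H$. So the choice $\delta=-\operatorname{tr}\sigma/D$ makes the product associative. Both choices are invariant and homogeneous.

**Step 3: the inverse of (17).** Put $\int u=(u,1)$ on $\mathsf B_g$. Multiplying the two factors of the inverse form gives the element $\epsilon=\chi\omega+c$. Hence $\int1=0$, $\int\epsilon=\chi$ and $\int\epsilon^2=2\chi c$.

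Send $\Delta_{ij}$ to the inverse form in positions $i,j$, and send $\kappa_r$ to $\int(-\epsilon)^{r+1}$. The Frobenius identities show that this defines algebra homomorphisms
$$S_I\to(\mathsf B_g^{\otimes I})^{\mathrm{Sp}}$$
compatible with substitution and integration. They send $\omega$, $\pi$ and $Y$ to the tensors of the same names. They kill $P_{g+1}$, whose image is an alternating tensor in $H^{\otimes(2g+2)}$.

We obtain a map $V_I/(V_I\cap\mathsf P_I)\to(\mathsf A_g\otimes H^{\otimes I})^{\mathrm{Sp}}$ sending each graph to itself. It is a left inverse of the surjection (17), so both maps are bijective. By (10), $S_I/\mathsf P_I\cong(\mathsf B_g^{\otimes I})^{\mathrm{Sp}}$. Theorem 2 and Proposition 5 complete the proof. ∎

## 8. Consequences

**Corollary 7.** *In each genus, Morita's Conjecture 6.5 for $M_g$ is equivalent to the completeness of the Faber–Zagier relations in cohomology. For $M_{g,1}$ it is equivalent to the completeness of Pixton's relations in cohomology. The conjecture for $M_g$ holds when $g\le23$ or $g=25$.*

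*Proof.* The equivalences are Theorem 1. Completeness in the stated genera is the result of Faber and Pixton recalled in §1.1, which also holds in cohomology [Pi2]. ∎

**Corollary 8.** *The relations $\big(\sum_{i,j}a_ia_j\pi_{ij}\big)^{g+1}=0$ of Randal-Williams [RW1], for all $n$ and $a\in\mathbb Z^n$, generate exactly the tautological ideal $\mathsf{FZ}$.*

*Proof.* For $n=2g+2$, the coefficient of $a_1\cdots a_n$ is $2^{g+1}(g+1)!\,P_{g+1}$. Conversely, $(2g+1)!!$ times the given power equals
$$\sum a_{i_1}\cdots a_{i_{2g+2}}\,P_{g+1}(i_1,\dots,i_{2g+2}).$$
So these relations generate $\mathsf P$, and Theorem 2 applies. ∎

This gives a new proof of the theorem of [PP]. The symmetric rigidified theta class on the universal Jacobian satisfies $\theta^{g+1}=0$ in the rational Chow ring [DM]. Its pullback under $(x_i)\mapsto\sum a_i(\chi x_i+K_C)$ is $-\frac{\chi^2}{2}\sum a_ia_j\pi_{ij}$. Hence all FZ relations hold in Chow.

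For the last two corollaries, let $\mathcal E\to X$ be a smooth oriented bundle with fibre $\#^g(S^k\times S^k)$, where $k$ is odd. The fibrewise diagonal and the vertical Euler class $\epsilon$ define homomorphisms $S_n\to H^*(\mathcal E^n;\mathbb Q)$, where $\mathcal E^n$ is the fibre power. The three Künneth projectors split the derived pushforward of $\mathbb Q$. Therefore
$$\Pi H^j(\mathcal E^n;\mathbb Q)=H^{j-nk}(X;\mathbb H^{\otimes n}),\tag{19}$$
where $\mathbb H$ is the local system of middle cohomology.

**Corollary 9.** *For every such bundle, the classes $\kappa_r=\int(-\epsilon)^{r+1}$ satisfy all Faber–Zagier relations of genus $g$.*

*Proof.* By (19), the class $P_{g+1}$ lies in $H^0(X;\mathbb H^{\otimes(2g+2)})$. On each fibre it is an alternating tensor of order $2g+2$, so it is zero. Apply Theorem 2 and Proposition 5. ∎

**Corollary 10.** *For every $g\ge6$, the ideal $\mathsf{FZ}$ does not contain all cohomological relations on $C_g^{12g-12}$.*

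*Proof.* Put $r=4g-4$ and consider $Y^{\otimes r}\in V_{3r}$. By (19), its class lies in $H^r(M_g;\mathbb H^{\otimes3r})$. This group is zero, because the mapping class group has virtual cohomological dimension $4g-5$ [Ha].

Let $\mathcal L\subset H$ be a Lagrangian, and specialize $Y$ to the universal element of $\wedge^3\mathcal L$. All contractions then vanish, so $W$ specializes to zero. Thus $\mathsf A_g$ surjects onto an exterior algebra on $\binom g3$ generators. Since $\binom g3\ge r$ for $g\ge6$, the algebra $\mathsf A_g$ is nonzero in degree $r$. That degree is spanned by the coefficients of $Y^{\otimes r}$. By Theorem 3, $Y^{\otimes r}\notin\mathsf{FZ}$. ∎

The idea of detecting products of Gross–Schoen classes with a Lagrangian cubic appears in [O]. That preprint presents a counterexample to Pixton's completeness conjecture, in Chow, for $g=10^{60}$. The counterexample of [CKPPPS] on $\overline M_{2,14}$ is supported on the boundary. Corollary 10 concerns smooth curves, and is a statement in cohomology only.

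For $g=4$, the same specialization shows that $Y^{\otimes3}\notin\mathsf{FZ}$. The vanishing of this class, asserted in the genus four computation of [PTY], therefore cannot follow from $\mathsf{FZ}$ alone. We do not use that computation.
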